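\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\A{\mathcal{A}}
\def\tA{\tilde{\mathcal{A}}}
\def\D{{\mathcal D}}
\def\p{\partial}
\def\st{\::\:}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tF}{\tilde{F}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\ta}{\tilde{a}}
\newcommand{\tk}{\tilde{k}}
\newcommand{\tg}{\tilde{g}}

\begin{document}
\title[Recovery of an unknown refractive medium]{Recovery of an Unknown
Refractive Medium in Inverse Stationary Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

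\begin{abstract}
In dimensions three and higher, the stationary albedo operator of a
scattering medium determines the underlying Riemannian manifold up to
isometry, and the coefficients along the observed rays up to gauge. Conjugate
points, trapped geodesics and any topology are allowed. If the boundary is
strictly convex, measurements on an arbitrarily small patch suffice. The only
other geometric hypothesis excludes perfect optical imaging. It holds
generically, and without it the singular part of the albedo kernel does not
determine the metric. We also prove stability estimates.
\end{abstract}

\maketitle

\section{Introduction}

We ask whether time independent measurements of radiation at the boundary of
a medium reveal its shape and its index of refraction, in addition to its
absorption and scattering. The medium is a smooth compact connected
Riemannian manifold $(M,g)$ with boundary, of dimension $n\geq3$. Neither $M$
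nor $g$ is known. The density $u$ of particles on the unit sphere bundle $SM$
obeys
\begin{align}\label{TE}
  -\D u(x,v)-a(x,v)u(x,v)+\int_{S_xM}k(x,v',v)u(x,v')\,dv'=0,
\end{align}
where $\D$ is the geodesic vector field, $a$ is the attenuation and $k$ is
the scattering kernel. The albedo operator $\A$ sends the values of $u$ on
incoming directions at $\p M$ to its values on outgoing directions. The
inverse problem is to find $(M,g,a,k)$ from $\A$.

For a known metric the problem has been studied extensively; see the survey
\cite{Ba09}. Choulli and Stefanov \cite{ChSt99} recovered $a(x)$ and $k$ in
Euclidean domains by separating the ballistic and single scattering
singularities of the kernel of $\A$, and Bal and Jollivet \cite{BaJo08}
proved stability. Local Euclidean data are considered in \cite{Ch20}.
McDowall \cite{Mc04} treated {\em simple} manifolds, those with strictly
convex boundary whose exponential maps are diffeomorphisms onto $M$. If $a$
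depends on the direction, $\A$ is unchanged by the gauge transformations
\begin{align}\label{gauge}
  \ta=a-\D\log\phi,\qquad
  \tk(x,v',v)=\frac{\phi(x,v)}{\phi(x,v')}\,k(x,v',v),
\end{align}
where $\log\phi$ and $\D\log\phi$ are bounded and $\phi=1$ over $\p M$. Pairs
related in this way are {\em gauge equivalent}. For a known simple metric
there is no other ambiguity \cite{StTa09,MST10}, and McDowall, Stefanov and
Tamasan \cite{MST11} showed that the gauge class depends on $\A$ in a
Lipschitz way.

Less is known about finding $g$. The ballistic part of $\A$ gives the
scattering relation, which reduces the question to boundary or lens rigidity;
see \cite{AsYa}. That route succeeds, for example, on simple surfaces
\cite{PeUh05} and under a convex foliation condition \cite{SUV21}, but it
uses only the geodesics that enter and leave where the measurements are made.
Kurylev, Lassas and Uhlmann \cite{KLU10} used scattered particles instead.
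They proved that the once broken geodesics, {\em together with their
lengths}, determine any compact manifold with boundary of dimension $n\geq3$,
and so recovered $g$ from the time dependent transport equation with $k>0$.
Interior travel times also suffice when they are observed on a patch of a
strictly convex boundary \cite{PaSa22}.

Stationary measurements contain no travel times. Single scattering tells us
which pairs of geodesics meet, but not where they meet. The closest earlier
result is due to Meyerson \cite{Me21}, who showed that this information,
given on the whole boundary, determines a simple manifold of dimension
$n\geq3$. Lassas, Saksala and Zhou \cite{LSZ18} recovered generic
non-trapping manifolds with strictly convex boundary from richer data, in
which the geodesics are already grouped according to the points they pass
through.

In Theorem \ref{main} we recover the manifold and the metric from the
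stationary albedo operator in the presence of conjugate points, trapped
geodesics and non-convex boundary. The theorem is local in the data: any open
beam of rays determines the region that it sweeps. In particular, one patch
of a strictly convex boundary determines all of $(M,g)$, and for the usual
scattering laws it determines $a$ and $k$ as well (Corollary \ref{standard}).
We exclude only media that form perfect images. Proposition \ref{sharp} shows
that some such exclusion is unavoidable for arguments based on the singular
part of $\A$. We also extend the estimate of \cite{MST11} beyond simple
manifolds, and prove H\"older stability for an unknown simple metric.

The main idea is to replace the missing clock by the symplectic structure of
the space of rays, which is known from the boundary. On the set of rays that
meet a given ray, the symplectic form equals $d(\cos\vartheta)\wedge dt$.
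Here $\vartheta$ is the angle of crossing and $t$ is the arc length along the
given ray. The kernel of this form detects rays that pass through a common
point. A variant of Maxwell's theorem on absolute optical instruments
\cite[\S4.2]{BoWo} then recovers $dt$.

\section{Transport of the boundary data along the rays}\label{sec:rays}

Let $S\subset\p M$ be open, with known induced metric, and put
$B^*S=\{(p,\eta)\in T^*S\st|\eta|<1\}$. A point $z=(p,\eta)$ labels the
inward unit vector $v_z$ at $p$ with tangential part $\eta$. We let it label
the outward vector $-v_z$ too. Sources and detectors are confined to a
nonempty open set
$$\Gamma\subset B^*S,$$
the {\em aperture}. We may assume that $\Gamma$ projects onto $S$. {\em Full
data} means $\Gamma=B^*\p M$. The aperture carries the canonical one-form
$\lambda=\eta\,dp$, the symplectic form $\omega=d\lambda$, and the symplectic
volume $dz$, which is the usual flux measure. When two media are compared, a
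tilde marks the objects belonging to the second. They share $S$, its induced
metric, and $\Gamma$; nothing is assumed about the rest of their boundaries.

Embed $(M,g)$ in a closed Riemannian manifold $\hat M$ of the same dimension.
Let $\gamma_z:\R\to\hat M$ be the geodesic with initial velocity $v_z$, and
set
\begin{gather*}
  \tau(z)=\inf\{t>0\st\gamma_z(t)\in\p M\}\in(0,\infty],\qquad
  \Theta(z,t)=(\gamma_z(t),\dot\gamma_z(t)),\\
  P=\{(z,t)\in\Gamma\times\R\st0<t<\tau(z)\},\qquad
  V=\Theta(P),\qquad M_\Gamma=\pi(V),
\end{gather*}
where $\pi$ is the projection to the base. The {\em ray} $z$ is the part of
$\gamma_z$ with $0\leq t\leq\tau(z)$. We write $-V=\{(x,-v)\st(x,v)\in V\}$.

The map $\Theta$ is a local diffeomorphism on $\Gamma\times\R$ and is
injective on $P$. Thus $z$ and $t$ are smooth functions on the open set $V$.
The geodesic flow preserves the contact form $\ip{v,dx}$ and the Liouville
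measure, so
\begin{align}\label{contact}
  \ip{v,dx}=dt+z^*\lambda,\qquad dx\,dv=dz\,dt\qquad\text{on }V.
\end{align}
In particular $\int_\Gamma\tau\,dz<\infty$, and $\tau$ is finite almost
everywhere.

We say that $\Gamma$ {\em covers} $M$ if every point of $M$ lies on a ray
from $\Gamma$. There are two basic examples.
\begin{enumerate}
\item[(a)] Full data cover $M$: join a point to a nearest boundary point.
\item[(b)] If $\p M$ is strictly convex, $B^*S$ covers $M$ for every nonempty
  open $S$. Indeed, a shortest path from a point of $S$ to any other point is
  a geodesic that meets $\p M$ only at its ends, and transversally.
\end{enumerate}

For $\zeta\in T_z\Gamma$ let
$J_\zeta(t)=d(\pi\circ\Theta)_{(z,t)}(\zeta,-\lambda(\zeta))$. By
\eqref{contact}, $\zeta\mapsto J_\zeta$ is an isomorphism onto the normal
Jacobi fields along $\gamma_z$. The {\em Jacobi curve} of $z$ is the family
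of $(n-1)$-dimensional subspaces
$$L(z,t)=\{\zeta\in T_z\Gamma\st J_\zeta(t)=0\}.$$
On $V$, the space $L(z,t)$ is the image under $dz$ of the vertical space
$\ker d\pi$. As a curve in the Grassmannian of $T_z\Gamma$ it is regular:
\begin{align}\label{regular}
  \p_tL(z,t)\neq0.
\end{align}
To see this, let $0\neq\zeta(t)\in L(z,t)$ be smooth and differentiate
$J_{\zeta(t)}(t)=0$. We get $J_{\dot\zeta}(t)=-\nabla_tJ_\zeta(t)\neq0$, so
$\dot\zeta\notin L(z,t)$.

Let $c(z,t)$ be the infinite jet at $(z,0)$ of the map
$(z_1,s)\mapsto L(z_1,t+s)$. We give the jets the topology of convergence of
each Taylor coefficient. Then $c(z,\cdot)$ is a continuous curve in a
Hausdorff space which does not depend on the medium. A smooth function is
called {\em flat} at a point if it vanishes there with all its derivatives.

\begin{definition}\label{image}
The ray $z$ {\em carries a perfect image} if there are
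$0\leq t<t+h\leq\tau(z)$ such that the derivative with respect to $v$ of the
map $S\hat M\ni(x,v)\mapsto\exp_x(hv)$ is flat, in all the variables $(x,v)$,
at $\Theta(z,t)$.
\end{definition}

This says that, to infinite order, each point near $\gamma_z(t)$ is focused
without aberration to a point near $\gamma_z(t+h)$. The property does not
depend on $\hat M$. The derivative in the definition sends the vertical
vector corresponding to $\zeta\in L(z,t)$ to $J_\zeta(t+h)$. It is therefore
flat exactly when $c(z,t)=c(z,t+h)$. Hence, for finite $\tau(z)$,
\begin{align}\label{injective}
  z\text{ carries no perfect image}\iff
  c(z,\cdot)\text{ is injective on }[0,\tau(z)].
\end{align}
Our geometric hypothesis is:
\begin{enumerate}
\item[(H)] For almost every $z\in\Gamma$, the ray $z$ carries no perfect
  image.
\end{enumerate}

\section{The singular structure of the albedo kernel}\label{sec:kernel}

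A pair $(a,k)$ of bounded Borel functions is {\em admissible} if
\begin{align}\label{subcritical}
  k\geq0,\qquad\int_{S_xM}k(x,v',v)\,dv\leq a(x,v').
\end{align}
Since geodesics may be trapped, we solve \eqref{TE} by the collision series,
which gives the minimal solution for nonnegative data. A particle starting
along a geodesic $\gamma$ next scatters at time $s$, into the direction $v$,
with probability
$$e^{-\int_0^sa(\gamma,\dot\gamma)}\,k(\gamma(s),\dot\gamma(s),v)\,ds\,dv,$$
as long as $\gamma$ has not met $\p M$. If $\gamma$ first meets $\p M$ at
time $s$, the particle leaves there with probability $e^{-\int_0^sa}$. By
\eqref{subcritical} these probabilities add up to at most one. Send in the
flux $f$ through $\Gamma$, record the particles that leave with a label in
$\Gamma$, and sum over the number of collisions. This defines the albedo
operator $\A:L^1(\Gamma)\to L^1(\Gamma)$, of norm at most one. Its kernel is
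the finite positive measure $\alpha$ on $\Gamma\times\Gamma$ given by
$$\alpha(f\otimes f')=\int_\Gamma f'\,\A f\,dz.$$

For $(x,v)\in V$ let $E_-(x,v)$ be $e^{-\int a}$ along the geodesic from its
entry point up to $(x,v)$. For $(x,v)\in-V$ let $E_+(x,v)$ be the same factor
from $(x,v)$ to the exit point. Let $\Gamma_0$ be the set of rays $z$ that
leave with a label $\beta(z)\in\Gamma$, and let $I(z)$ be the integral of $a$
over the ray. The {\em manifold of crossings}
$$Y=\{(x,v,w)\st(x,v),(x,w)\in V,\ w\neq\pm v\}$$
has dimension $3n-2$. On $Y$ we have the functions $(z,t)=\Theta^{-1}(x,v)$
and $(z',t')=\Theta^{-1}(x,w)$, with values in $P$, and the map
$$F=(z,z'):Y\to\Gamma\times\Gamma.$$
This map is an immersion. Indeed, a vector in $\ker dF$ moves both $(x,v)$
and $(x,w)$ along the geodesic flow. Its base component is parallel to both
$v$ and $w$, so it is zero, and then the vector is zero.

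\begin{proposition}\label{kernel}
Let $\alpha_0$, $\alpha_1$, $\alpha_2$ be the contributions to $\alpha$ of
the particles with no collision, one collision, and at least two collisions.
Then
\begin{align}
  \alpha_0(f\otimes f')&=\int_{\Gamma_0}e^{-I(z)}f(z)f'(\beta(z))\,dz,
  \label{alpha0}\\
  \alpha_1&=F_*(\kappa\,dx\,dv\,dw),\qquad
  \kappa=E_-(x,v)\,k(x,v,-w)\,E_+(x,-w),\label{alpha1}
\end{align}
and $\alpha_2$ is absolutely continuous with respect to $dz\,dz'$. For any
two media,
\begin{align}\label{split}
  |\alpha-\tilde\alpha|=|\alpha_0-\tilde\alpha_0|
  +|\alpha_1-\tilde\alpha_1|+|\alpha_2-\tilde\alpha_2|.
\end{align}
\end{proposition}

\begin{proof}
The formulas follow from the definitions and \eqref{contact}.

Consider particles with $j\geq2$ collisions. Fix $z$ and the history up to
the arrival at the point $x$ of collision number $j-1$. The direction $v$ and
the length $s$ of the next flight, and the direction after the last
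collision, have a joint density. Conjugate points are isolated along each
geodesic, so $(v,s)\mapsto\exp_x(sv)$ is a local diffeomorphism outside a
closed null set. Thus the state after the last collision has a density on
$SM$. By \eqref{contact} the exit label has a density on $\Gamma$. This
proves the claim about $\alpha_2$.

The measure $\alpha_0$ is carried by a smooth image of $V\cap-V$, a manifold
of dimension $2n-1<3n-2$. As $F$ is an immersion, $\alpha_1$ vanishes on sets
of zero $(3n-2)$-dimensional Hausdorff measure. It is carried by $F(Y)$,
which is Lebesgue null because $3n-2<4n-4$. The same holds for the second
medium. So the three differences in \eqref{split} are mutually singular.
\end{proof}

\section{Statement of the main results}

\begin{theorem}\label{main}
Let $(M,g)$ and $(\tM,\tg)$ be smooth compact connected Riemannian manifolds
with boundary, of dimension $n\geq3$, with a common aperture $\Gamma$. Assume
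that $(M,g)$ satisfies {\rm(H)}. Let $(a,k)$ and $(\ta,\tk)$ be admissible,
with $k,\tk>0$ almost everywhere, and suppose that $\A=\tA$. Then:
\begin{enumerate}
\item[(i)] $\tau=\tilde\tau$ on $\Gamma$, and
  $\psi(\gamma_z(t))=\tilde\gamma_z(t)$ defines a Riemannian isometry
  $\psi:M_\Gamma\to\tM_\Gamma$.
\item[(ii)] If $\Gamma$ covers $M$, then $\psi$ extends to an isometry of $M$
  onto $\tM$ which is the identity on $S$. This applies to full data on any
  $M$, and to $\Gamma=B^*S$ for any patch $S$ if $\p M$ is strictly convex.
\item[(iii)] Identify $M_\Gamma$ with $\tM_\Gamma$ by $\psi$. There is a
  positive function $\phi$ on $V\cup-V$, with $\log\phi$ Lipschitz along
  almost every ray and $\phi=1$ at the ends labeled by $\Gamma$, such that
  \eqref{gauge} holds almost everywhere: on $V\cup-V$ for $a$, and on
  $\{(x,v')\in V,\ (x,v)\in-V\}$ for $k$. For full data on a non-trapping
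  manifold, $(a,k)$ and $(\ta,\tk)$ are gauge equivalent.
\end{enumerate}
\end{theorem}

Here non-trapping means that the geodesic segments in the interior of $M$
have bounded length. No geometric hypothesis is placed on $\tM$.

Part (iii) says nothing about directions that are not connected to the
aperture. For the usual scattering laws those directions are determined too,
and the gauge disappears.

\begin{corollary}\label{standard}
In Theorem \ref{main}, let $\Gamma$ cover $M$. Suppose that in both media the
attenuation depends only on $x$, and the scattering kernel is a function of
$x$ and $\ip{v',v}$ which is real analytic in $\ip{v',v}\in(-1,1)$. Then the
isometry $\psi$ carries $(a,k)$ to $(\ta,\tk)$ almost everywhere.
\end{corollary}

This includes isotropic, Rayleigh and Henyey--Greenstein scattering, with
merely measurable dependence on $x$. Suppose also that $M=\tM\subset\R^n$ and
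that both metrics are conformal to the Euclidean one. By Liouville's theorem
$\psi$ is a M\"obius map. It fixes $S$ and preserves its sides, so it is the
identity. The index of refraction itself is then determined.

Parts (i) and (ii) come from a rigidity theorem for intersections of
geodesics.

\begin{theorem}\label{rigidity}
Let $(M,g)$, $(\tM,\tg)$ and $\Gamma$ be as in Theorem \ref{main}, with
$(M,g)$ satisfying {\rm(H)}. Suppose that
\begin{align}\label{same}
  F(y)\in\tF(\tY)\ \text{ for a.e. }y\in Y,\qquad
  \tF(\tilde y)\in F(Y)\ \text{ for a.e. }\tilde y\in\tY.
\end{align}
Then conclusions {\rm(i)} and {\rm(ii)} of Theorem \ref{main} hold.
\end{theorem}

Condition \eqref{same} holds if the same pairs of rays meet in the interiors
of $M$ and $\tM$, since the pairs that meet tangentially form a set of
dimension less than $3n-2$. The case of simple manifolds with full
intersection data is Meyerson's theorem \cite{Me21}.

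The next result describes the role of (H).

\begin{proposition}\label{sharp}
Let $n\geq3$.
\begin{enumerate}
\item[(i)] A ray with no pair of conjugate points of multiplicity $n-1$
  carries no perfect image.
\item[(ii)] On each closed $n$-manifold there is a residual set of smooth
  metrics for which no ray of any smooth domain carries a perfect image.
\item[(iii)] There are two non-isometric metrics on the closed $n$-ball, and
  admissible pairs with $k,\tk$ bounded below by a positive constant, such
  that with full data $F(Y)=\tF(\tY)$, $\alpha_0=\tilde\alpha_0$ and
  $\alpha_1=\tilde\alpha_1$.
\end{enumerate}
\end{proposition}

So Theorem \ref{rigidity} is false without (H). We do not know whether the
multiple scattering term $\alpha_2$ can be used to remove (H) from Theorem
\ref{main}.

We turn to stability, with full data.

\medskip
{\bf Case of a known metric:} We regard $\tau$ as a function on $V$ which is
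constant along rays. Positivity of $k$ is not needed here.

\begin{theorem}\label{lipschitz}
Let $(M,g)$ be non-trapping, of dimension $n\geq3$, and satisfy {\rm(H)} with
full data. Let $(a,k)$, $(\ta,\tk)$ be admissible with $a,\ta\leq\Sigma$.
Then some $(a',k')$ gauge equivalent to $(a,k)$ satisfies
$$\|\tau(a'-\ta)\|_{L^\infty}+\|k'-\tk\|_{L^1}
  \leq C\|\A-\tA\|_{L^1\to L^1},$$
where $C$ depends only on $\Sigma$ and $(M,g)$.
\end{theorem}

{\bf Case of an unknown metric:} A change of metric moves the singularities
of $\alpha$, so the operator norm is too strong. In the spirit of
\cite{BaJo18} we use the weak norm
$$\|\A-\tA\|_w=\sup\bigl\{|(\alpha-\tilde\alpha)(f\otimes f')|\st
  \|f\|_{C^1},\|f'\|_{C^1}\leq1\bigr\}.$$

\begin{theorem}\label{holder}
Let $\mathcal F$ be a $C^\infty$-compact family of simple metrics on $M$,
$n\geq3$, which all agree on a fixed neighborhood of $\p M$. Let
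$g,\tg\in\mathcal F$, and let the admissible coefficients satisfy
$a,\ta\leq\Sigma$ and $\rho^{-1}\leq k,\tk\leq\rho$. Then, with full data,
the Gromov--Hausdorff distance satisfies
$$d_{GH}\bigl((M,g),(M,\tg)\bigr)\leq C\|\A-\tA\|_w^{1/(12n+4)},$$
where $C$ depends only on $\mathcal F$, $\Sigma$ and $\rho$.
\end{theorem}

\section{Preliminary results on crossing rays}\label{sec:local}

This section does not use (H). We write a tangent vector to $Y$ in $\ker dx$
as $(\delta v,\delta w)$, where $\delta v\perp v$ and $\delta w\perp w$.
Consider the two distributions
$$D=\{(\delta v,0)\st\delta v\perp v,w\},\qquad
  D'=\{(0,\delta w)\st\delta w\perp v,w\}.$$
Each turns one ray about the other, with the point and the angle of crossing
fixed. Both have rank $n-2\geq1$. The first lemma shows that they can be read
off from the image of $F$.

\begin{lemma}\label{characteristic}
{\rm(i)} $D'$ is the kernel of the restriction of $(z')^*\omega$ to
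$\ker dz$, and $D$ is the kernel of the restriction of $z^*\omega$ to
$\ker dz'$.

{\rm(ii)} Near each point of $Y$ there are sections $A$ of $D$ and $A'$ of
$D'$ such that, at that point, $dz\bigl(D+\R[A,A']\bigr)=L(z,t)$.
\end{lemma}

\begin{proof}
(i) By \eqref{contact}, $(z')^*\omega=d\ip{w,dx}$. A level set of $z$ in $Y$
is parametrized by $t$ and $w$, and on it $dx=v\,dt$. Hence on this level set
$$(z')^*\omega=d\mu\wedge dt,\qquad\mu=\ip{v,w}.$$
The forms $d\mu$ and $dt$ are independent there, because $w\neq\pm v$. The
kernel is thus given by $dt=d\mu=0$, which is $D'$. The other statement is
symmetric.

(ii) Use an orthonormal frame to regard $v$ and $w$ as vectors in $\R^n$. Let
$v^*,w^*$ be the basis of their span that is dual to $v,w$. Fix a unit vector
$e$ which is orthogonal to $v$ and $w$ at the given point, and put
$$e^\perp=e-\ip{e,v}v^*-\ip{e,w}w^*,\qquad
  A=(e^\perp,0),\qquad A'=(0,e^\perp).$$
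At the given point the derivatives of $e^\perp$ along $A$ and $A'$ are $-v^*$
and $-w^*$. So $[A,A']=(w^*,-v^*)$. The vector $w^*$ and the space
$\{v,w\}^\perp$ span $v^\perp$. Therefore $D+\R[A,A']$ projects onto the
vertical space at $(x,v)$, which $dz$ maps onto $L(z,t)$.
\end{proof}

The next proposition is the central step. It shows that the Jacobi curve and
its arc length parameter are locally determined. We must allow the images of
$F$ and $\tF$ to have many sheets, which may overlap on sets with empty
interior.

\begin{proposition}\label{local}
For any two manifolds with a common aperture there is a null set
$\mathcal N\subset Y$ with the following property. If $y\notin\mathcal N$ and
$F(y)=\tF(\tilde y)=(z,z')$, then
$$c(z,t(y))=\tilde c(z,\tilde t(\tilde y)),\qquad
  c(z',t'(y))=\tilde c(z',\tilde t'(\tilde y)).$$
\end{proposition}

\begin{proof}
Cover $\tY$ by countably many open sets $U$ on which the immersion $\tF$ has
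a smooth left inverse $\Pi$, defined on an open neighborhood of $\tF(U)$. For
each $U$ put $\Psi=\Pi\circ F$, a smooth map on an open subset of $Y$. Let
$\Lambda$ be the set of Lebesgue density points, in this open subset, of the
relatively closed set $\{\tF\circ\Psi=F\}$. Let $\mathcal N$ be the union
over all $U$ of the null sets $\{\tF\circ\Psi=F\}\setminus\Lambda$. If $y$
and $\tilde y$ are as in the statement and $\tilde y\in U$, then
$y\in\Lambda$ and $\Psi(y)=\tilde y$.

Identities on $\Lambda$ may be differentiated. Indeed, every point of
$\Lambda$ is a density point of $\Lambda$, so near such a point $\Lambda$
lies in no hypersurface. A locally defined smooth function that vanishes on
$\Lambda$ therefore has zero differential on $\Lambda$. By induction it is
flat on $\Lambda$.

In particular $d\tF\,d\Psi=dF$ on $\Lambda$, so $\Psi$ is a diffeomorphism
near $y$. We work in that neighborhood and pull back by $\Psi$ all objects
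defined on $\tY$, keeping their names. On $\Lambda$ the maps $\tilde z$,
$\tilde z'$ agree with $z$, $z'$ to infinite order.

{\em Step 1: the Jacobi curves meet.} By Lemma \ref{characteristic}(i),
$D=\tilde D$ and $D'=\tilde D'$ on $\Lambda$. Take $A$, $A'$ as in Lemma
\ref{characteristic}(ii) at a point of $\Lambda$. In local coordinates on
$\tM$ we have $A\tilde x=A'\tilde x=0$ on $\Lambda$. Differentiating gives
$[A,A']\tilde x=0$ on $\Lambda$. So $D+\R[A,A']$ lies in $\ker d\tilde x$,
which $d\tilde z$ maps onto $\tilde L(z,\tilde t)$. Comparing dimensions, we
get
\begin{align}\label{LL}
  L(z,t)=\tilde L(z,\tilde t)\qquad\text{on }\Lambda.
\end{align}

{\em Step 2: rays through one point correspond to rays through one point.}
A vector $Z=(0,\delta w)$ annihilates $z$ and $t$. Differentiate \eqref{LL}
along $Z$. By \eqref{regular} we find $Z\tilde t=0$ on $\Lambda$. Also
$Z\tilde z=0$ there, so $Z\tilde x=0$. Exchanging the two rays gives the same
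conclusion for $Z=(\delta v,0)$. Hence
\begin{align}\label{fibers}
  \ker dx=\ker d\tilde x\qquad\text{on }\Lambda.
\end{align}

{\em Step 3: the two clocks run at the same rate.} Let $h=\tilde t-t$. By
\eqref{contact},
\begin{align}\label{forms}
  \ip{\tilde v,d\tilde x}_{\tg}=\ip{v,dx}_g+dh\qquad\text{on }\Lambda.
\end{align}
By \eqref{fibers} and \eqref{forms}, the derivatives of $\tilde x$ and $h$ in
the fiber variables $(v,w)$ vanish on $\Lambda$, and so are flat there. Fix
$y_0\in\Lambda$, with base point $x_0$. On the fiber $\{x=x_0\}$ the
functions $\tilde x$, $\p_x\tilde x$ and $\p_xh$ are then constant up to
errors flat at $y_0$. Call their values at $y_0$ respectively $\tilde x_0$,
$B$ and $b$. The matrix $B$ is invertible by \eqref{fibers}.

Let $\xi$ and $\tilde\xi$ be the unit covectors dual to $v$ and $\tilde v$.
On the fiber, \eqref{forms} gives $B^T\tilde\xi=\xi+b$ up to a flat error.
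Define the positive definite quadratic form
$Q(\xi)=|(B^T)^{-1}\xi|^2_{\tg(\tilde x_0)}$. The function
$$\xi\mapsto Q(\xi+b)-1$$
on the unit sphere of $T^*_{x_0}M$ is flat at one point. It is real analytic,
so it vanishes on the whole sphere. Comparing its values at $\xi$ and $-\xi$
shows that $b$ is $Q$-orthogonal to every $\xi$. Thus $b=0$.

We have shown that $dh=0$ on $\Lambda$, so $h-h(y)$ is flat at $y$. By
\eqref{LL}, the maps $L(z,t)$ and $\tilde L(z,t+h(y))$ on $Y$ agree to
infinite order at $y$. As $(z,t):Y\to P$ is a submersion, this is the first
asserted identity. The second follows by exchanging the rays.
\end{proof}

\section{Uniqueness modulo isometries and gauge transformations}

\begin{proof}[Proof of Theorem \ref{rigidity}]
We first recover the parametrization of almost every ray. The fibers of
$(z,t):Y\to P$ are nonempty open subsets of spheres. So \eqref{same},
Proposition \ref{local} and Fubini's theorem show that, for almost every $z$,
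$$c(z,t)\in\tilde c\bigl(z,(0,\tilde\tau(z))\bigr)
  \quad\text{for a.e. }t\in(0,\tau(z)).$$
The same holds with the manifolds exchanged. Let $G\subset\Gamma$ be the set
of full measure on which both statements hold, $\tau$ and $\tilde\tau$ are
finite, and the ray of $M$ carries no perfect image.

Fix $z\in G$. By continuity and compactness,
$c(z,[0,\tau(z)])=\tilde c(z,[0,\tilde\tau(z)])$. By \eqref{injective},
$c(z,\cdot)$ is a homeomorphism of $[0,\tau(z)]$ onto this set. Hence there
is a continuous surjection $\sigma:[0,\tilde\tau(z)]\to[0,\tau(z)]$ with
$c(z,\sigma(s))=\tilde c(z,s)$. In particular,
$$L(z,\sigma(s))=\tilde L(z,s),\qquad
  (\p_tL)(z,\sigma(s))=(\p_t\tilde L)(z,s).$$
The first identity and \eqref{regular} show that $\sigma$ is smooth.
Differentiating it and using the second gives $\sigma'=1$. Since $\sigma$ is
onto, it is the identity. Therefore
\begin{align}\label{onG}
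  \tau(z)=\tilde\tau(z),\quad\text{and}\quad
  c(z,\cdot)=\tilde c(z,\cdot)\text{ is injective on }[0,\tau(z)],
  \qquad z\in G.
\end{align}

Next we claim that for every $z\in\Gamma$
\begin{align}\label{liminf}
  \tau(z)=\liminf_{G\ni z_1\to z}\tau(z_1).
\end{align}
Rays start transversally and the interior of $M$ is open, so $\tau$ is lower
semicontinuous. For the other inequality we may assume $\tau(z)<\infty$. The
map $\pi\circ\Theta$ is open and sends $(z,\tau(z))$ to $\p M$. So every
neighborhood of $(z,\tau(z))$ contains a nonempty open set mapped outside
$M$. That set contains a point $(z_1,t_1)$ with $z_1\in G$, and
$\tau(z_1)<t_1$. This proves \eqref{liminf}. It holds for $\tilde\tau$ as
well, so $\tau=\tilde\tau$ everywhere and $P=\tilde P$.

For almost every $y\in Y$ we have $z,z'\in G$, $y\notin\mathcal N$, and
$F(y)=\tF(\tilde y)$ for some $\tilde y$. Proposition \ref{local} and
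\eqref{onG} force $\tilde t(\tilde y)=t(y)$ and $\tilde t'(\tilde y)=t'(y)$.
Thus $\tilde\gamma_z(t)=\tilde\gamma_{z'}(t')$. Such $y$ are dense among all
triples $(x,v,w)$ with $(x,v),(x,w)\in V$, so the equality holds for all of
these triples. The argument is symmetric in the two manifolds, since
\eqref{onG} is. We conclude that for $(z,t),(z',t')\in P$,
$$\gamma_z(t)=\gamma_{z'}(t')\iff\tilde\gamma_z(t)=\tilde\gamma_{z'}(t').$$
So $\psi$ is a well defined bijection. It is a diffeomorphism, because
$P\to M_\Gamma$ and $P\to\tM_\Gamma$ are surjective submersions. By
\eqref{contact}, $\psi$ pulls back the unit covector dual to
$\dot{\tilde\gamma}_z(t)$ to the one dual to $\dot\gamma_z(t)$. At each
$x\in M_\Gamma$ the duals of $g$ and $\psi^*\tg$ therefore agree on an open
cone of covectors. Being quadratic forms, they are equal. This proves (i).

Suppose that $\Gamma$ covers $M$. Then $M_\Gamma$ is the interior of $M$. The
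map $\psi$ does not increase distances, so it extends continuously to $M$.
Each point of $\p M$ is an end of a ray, and is sent to the corresponding end
in $\p\tM$. Hence $\psi(M_\Gamma)=\psi(M)\setminus\p\tM$. This set is both
open and closed in the connected interior of $\tM$, so it is the whole
interior. An isometry of the interiors extends to an isometry of their metric
completions $M$ and $\tM$. It preserves the distance to the boundary and the
normal geodesics, so it is smooth in boundary normal coordinates. It fixes
each point $\gamma_z(0)$ of $S$. This proves (ii).
\end{proof}

\begin{lemma}\label{one_sheet}
Under {\rm(H)}, the map $F$ is injective outside a null set. Hence for two
admissible pairs on the same manifold,
$|\alpha_1-\tilde\alpha_1|(\Gamma\times\Gamma)
=\|\kappa-\tilde\kappa\|_{L^1(Y)}$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{local} to two copies of $M$. For almost every $y$ we
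have $y\notin\mathcal N$, and both rays have finite length and carry no
perfect image. If then $F(\tilde y)=F(y)$, \eqref{injective} shows that
$\tilde y$ and $y$ have the same $t$ and $t'$. So $\tilde y=y$. The second
statement follows from \eqref{alpha1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{split}, $\alpha_0=\tilde\alpha_0$ and $\alpha_1=\tilde\alpha_1$.
Thus $\alpha_1$ vanishes outside $\tF(\tY)$, and $\tilde\alpha_1$ vanishes
outside $F(Y)$. Since $\kappa,\tilde\kappa>0$ almost everywhere, \eqref{same}
holds. Theorem \ref{rigidity} gives (i) and (ii).

After the identification by $\psi$, the two media have the same $V$, $Y$ and
$F$. Lemma \ref{one_sheet} gives $\kappa=\tilde\kappa$ almost everywhere. By
\eqref{alpha0}, $E_-E_+=\tilde E_-\tilde E_+$ almost everywhere on
$V\cap-V$. So the definitions
$$\phi=\tilde E_-/E_-\ \text{ on }V,\qquad
  \phi=E_+/\tilde E_+\ \text{ on }-V$$
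agree on almost every ray. They give $\D\log\phi=a-\ta$ and the stated
boundary values. The equality $\kappa=\tilde\kappa$ is the second relation in
\eqref{gauge}.

The geodesics of $\hat M$ that are somewhere tangent to $\p M$ fill a null
subset of $S\hat M$. So for full data on a non-trapping manifold, $V\cap-V$
has full measure in $SM$. Moreover $\log\phi$ is bounded. Then $\phi$ is a
gauge transformation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{standard}]
By \eqref{gauge}, the locally bounded function
$\log\phi(x,-w)-\log\phi(x,v)$ on $Y$ depends only on $x$ and $\ip{v,w}$.
Sections of $D$ annihilate $x$, $w$ and $\ip{v,w}$. So they annihilate
$\log\phi(x,v)$ in the sense of distributions. This relation depends smoothly
on $w$, and hence holds for each fixed $w$. As $w$ ranges over an open set,
the spaces $\{v,w\}^\perp$ span $v^\perp$. Thus, locally on $V$, we have
$\log\phi=\chi(x)$ for some function $\chi$, and
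$$(a-\ta)(x)=d\chi_x(v).$$
The functions $1,v^1,\dots,v^n$ are linearly independent on every open subset
of the sphere. Therefore $a=\ta$, and $\phi=1$. For almost every $x$ the
kernels $k$ and $\tk$ now agree on an interval of values of $\ip{v',v}$. By
analyticity they agree on $(-1,1)$.
\end{proof}

\section{Stability of the equivalence classes and of the metric}

\begin{proof}[Proof of Theorem \ref{lipschitz}]
Let $\eps=\|\A-\tA\|_{L^1\to L^1}$ and $T=\sup\tau$. Computing the total
variation with partitions into rectangles gives
$|\alpha-\tilde\alpha|(U\times\Gamma)\leq\eps\int_Udz$ for Borel sets
$U\subset\Gamma$. As above, $\Gamma_0$ and $V\cap-V$ have full measure. By
Proposition \ref{kernel} and Lemma \ref{one_sheet},
$$|e^{-I}-e^{-\tilde I}|\leq\eps\ \text{ a.e.},\qquad
  \|\kappa-\tilde\kappa\|_{L^1(Y)}\leq C\eps.$$
Hence $|I-\tilde I|\leq\min(e^{\Sigma T}\eps,\Sigma\tau)$.

We use the representative chosen in \cite{MST11}. The function
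$a'=\ta+(I-\tilde I)/\tau$ is bounded and has the same integrals over rays as
$a$. So $\phi=E_-'/E_-$ is a gauge transformation. It takes $(a,k)$ to a pair
$(a',k')$ with $\kappa'=\kappa$. The estimate for $a'-\ta$ is immediate. With
the arguments as in \eqref{alpha1},
$$k'-\tk=\frac{\kappa-\tilde\kappa}{E'_-E'_+}
  +\tk\,\Bigl(\frac{\tilde E_-\tilde E_+}{E'_-E'_+}-1\Bigr).$$
Here $|\log(E'_\pm/\tilde E_\pm)|\leq\min(e^{\Sigma T}\eps,\Sigma T)$, and
$\|\tk\|_{L^1}\leq C$ by \eqref{subcritical}. The estimate for $k'-\tk$
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
All constants below are uniform, by compactness of $\mathcal F$. Let $\eps>0$
be any upper bound for $\|\A-\tA\|_w$. We may assume that it is small. Put
$r=\eps^{1/(3n+1)}$ and $\delta=r^{1/4}$.

Choose an open collar $\mathcal C$ of $\p M$ on which the metrics agree and
which is foliated by strictly convex parallel hypersurfaces. A geodesic
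through a point of $\mathcal C$ reaches $\p M$ within $\mathcal C$ in at
least one of its two directions. Let $K=M\setminus\mathcal C$, and let $K'$
be a compact neighborhood of $K$ in the interior of $M$. The rays that meet
$K'$ have both labels in a fixed compact set $\Gamma'\subset\Gamma$. We write
$d$ and $\tilde d$ for the two distance functions, and $\p_p$ for the
differential along $\p M$. The ray from $p$ through $x$ has the label
$(p,-\p_pd(p,x))$.

{\em Step 1: bounds for the kernel.} For $f\geq0$ on $\Gamma$ let
$\bar f(x)=\int_{S_xM}f(z(x,v))\,dv$. We claim that, for $f,f'\geq0$,
\begin{align}\label{bounds}
  \alpha_1(f\otimes f')\leq C\int_M\bar f\bar f'\,dx,\qquad
  \alpha_2(f\otimes f')\leq
  C\iint\frac{\bar f(x)\bar f'(x')}{d(x,x')^{n-1}}\,dx\,dx'.
\end{align}
The first bound follows from \eqref{alpha1}. For the second, polar
coordinates show that each flight between two collisions contributes at most
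the kernel $Cd(x,x')^{1-n}$. A composition of $j$ such kernels is at most
$C_jd(x,x')^{1-n}$, and is bounded if $j=n+1$. For longer histories, use this
bound on the last $n+1$ of these flights. Each earlier flight ends in a
scattering with probability at most $1-e^{-\Sigma\diam M}$. So the series
converges and \eqref{bounds} follows.

For $z\in\Gamma'$ choose $0\leq f_z\leq1$, equal to one on the ball of radius
$r$ about $z$, supported in the ball of radius $2r$, and with
$\|f_z\|_{C^1}\leq C/r$. Then
\begin{align}\label{weak}
  |(\alpha-\tilde\alpha)(f_z\otimes f_{z'})|\leq Cr^{3n-1}.
\end{align}
For either metric, $\bar f_z$ is supported within distance $Cr$ of the ray
$z$, and
\begin{align}\label{bump}
  \int_M\bar f_z\,dx\leq Cr^{2n-2},\qquad\bar f_z\leq Cr^{n-1}.
\end{align}
The first inequality comes from \eqref{contact}. For the second, consider two
rays through $x$ whose labels are $O(r)$ apart. They reach $x$ at times
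$O(r)$ apart, by the triangle inequality, and hence with directions $O(r)$
apart.

{\em Step 2: the boundary distances.} Let the $g$-ray $z$ meet $K'$, and take
$z'=\beta(z)$. Then $\alpha_0(f_z\otimes f_{z'})\geq r^{2n-2}/C$. By
\eqref{bounds} and \eqref{bump}, $\tilde\alpha_1+\tilde\alpha_2$ contributes
at most $Cr^{3n-3}$. So \eqref{weak} forces
$\tilde\alpha_0(f_z\otimes f_{z'})>0$. The remaining rays stay in
$\mathcal C$, where the metrics agree. Thus
\begin{align}\label{exit}
  |\beta-\tilde\beta|\leq Cr\quad\text{on }\Gamma.
\end{align}
For nearby $p,q\in\p M$ we have $d=\tilde d$. For the other pairs,
\eqref{exit} gives $\p_pd(p,q)=\p_p\tilde d(p,\tilde q)$ with $\tilde q$
within $Cr$ of $q$. So $|\p_p(d-\tilde d)|\leq Cr$. Integrating along the
connected manifold $\p M$, we get
\begin{align}\label{bdist}
  |d-\tilde d|\leq Cr\quad\text{on }\p M\times\p M.
\end{align}

{\em Step 3: the manifolds of crossings are close.} Let
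$$Y_1=\{x\in K',\ |\ip{v,w}|\leq1/2\},\qquad Y_0=\{x\in K,\ v\perp w\}.$$
Let $y\in Y_1$ and $F(y)=(z,z')$. By \eqref{alpha1},
$\alpha_1(f_z\otimes f_{z'})\geq r^{3n-2}/C$. Let $\ell$ be the distance
between the $\tg$-rays $z$ and $z'$. If $\ell$ exceeds a large multiple of
$r$, then $\tilde\alpha_0$ and $\tilde\alpha_1$ vanish on $f_z\otimes
f_{z'}$, and \eqref{bounds}--\eqref{bump} give
$$r^{3n-2}\leq Cr^{4n-4}\ell^{1-n}+Cr^{3n-1}.$$
In either case $\ell\leq Cr^{(n-2)/(n-1)}\leq Cr^{1/2}$.

By simplicity and compactness, the four ends of the two $g$-rays are
uniformly separated. By \eqref{exit} so are those of the two $\tg$-rays. In a
simple manifold, two rays with four distinct ends cannot meet on the boundary
or tangentially. So, again by compactness, the closest approach of the
$\tg$-rays occurs uniformly far from $\p M$, and at an angle uniformly far
from $0$ and $\pi$. Moving the second ray by $O(\ell)$ produces a crossing
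$\tilde y$, in a uniformly compact part of $\tY$, with
$|\tF(\tilde y)-F(y)|\leq Cr^{1/2}$.

For a simple metric $\tF$ is an injective immersion. Near the image of that
compact part it therefore has a tubular neighborhood of uniform size, with a
left inverse $\Pi$ bounded in $C^2$. The map $\Psi=\Pi\circ F$ satisfies
$|\tF\circ\Psi-F|\leq Cr^{1/2}$ on $Y_1$. By interpolation between $C^0$ and
$C^2$, the maps $\tF\circ\Psi$ and $F$, and their differentials, differ by at
most $C\delta$ on $Y_0$. In particular $d\Psi$ has a bounded inverse there.

{\em Step 4: matching the points.} By Lemma \ref{characteristic}(i), each of
$D$ and $D'$ is obtained from $dF$ and $\omega$ by twice taking the kernel of
a linear map. These linear maps have fixed ranks, and their nonzero singular
values are bounded below. The same operations, with the same ranks, produce
$d\Psi^{-1}\tilde D$ and $d\Psi^{-1}\tilde D'$ from $d(\tF\circ\Psi)$.
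Corresponding subspaces are thus within $C\delta$ of each other, and
\begin{align}\label{almost}
  |d(\tilde x\circ\Psi)Z|\leq C\delta|Z|
  \qquad\text{on }Y_0,\text{ for }Z\in D\cup D'.
\end{align}

For $x\in K$ choose unit vectors $v_0\perp w_0$ at $x$, and put
$\psi(x)=\tilde x(\Psi(x,v_0,w_0))$. Given $v\in S_xM$, choose a unit vector
$w$ orthogonal to $v_0$ and $v$. Rotate $w_0$ to $w$ within $v_0^\perp$, and
then $v_0$ to $v$ within $w^\perp$. This path lies in $Y_0$, has length at
most $2\pi$, and is tangent first to $D'$ and then to $D$. By \eqref{almost},
the crossing $\Psi(x,v,w)$ is based within $C\delta$ of $\psi(x)$. Its first
label is within $C\delta$ of $z(x,v)$. As $v$ varies, the starting point $p$
of the ray $z(x,v)$ covers $\p M$. We obtain
$$\bigl|\p_p\bigl(\tilde d(p,\psi(x))-d(p,x)\bigr)\bigr|\leq C\delta,
  \qquad p\in\p M.$$
So $\tilde d(\cdot,\psi(x))-d(\cdot,x)$ is within $C\delta$ of a constant on
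$\p M$. For each point of a simple manifold,
$$\min_{p,q\in\p M}\bigl(d(p,x)+d(x,q)-d(p,q)\bigr)=0.$$
Applying this to $x$ and to $\psi(x)$, and using \eqref{bdist}, shows that
the constant is $O(\delta)$. Hence
\begin{align}\label{close}
  \max_{p\in\p M}|\tilde d(p,\psi(x))-d(p,x)|\leq C\delta.
\end{align}

For $x\in\mathcal C$ put $\psi(x)=x$. Prolong the $g$-geodesic from $p$
through $x$ to its exit point $q$. If the arc from $p$ to $x$ lies in
$\mathcal C$, then $\tilde d(p,x)=d(p,x)$. Otherwise the arc from $x$ to $q$
lies in $\mathcal C$, and
$$\tilde d(p,x)\geq\tilde d(p,q)-d(x,q)\geq d(p,x)-Cr.$$
Exchanging the metrics, we see that \eqref{close} holds on $\mathcal C$ too.

Geodesics of a simple manifold minimize up to the boundary. So
$x\mapsto d(\cdot,x)$ embeds $(M,g)$ isometrically in $C(\p M)$, and likewise
for $\tg$. By \eqref{close} and its counterpart with the media exchanged, the
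two images are within Hausdorff distance $C\delta=C\eps^{1/(12n+4)}$.
\end{proof}

\section{Media with perfect images}

We prove here Proposition \ref{sharp}. Part (i) is immediate, since
$L(z,t)=L(z,t+h)$ means that the two points are conjugate with multiplicity
$n-1$.

\begin{proof}[Proof of part {\rm(ii)}]
Suppose that $z$ carries a perfect image, and let $X=\Theta(z,t)$ and
$X'=\Theta(z,t+h)$ be as in Definition \ref{image}. These vectors are
distinct. Otherwise $\gamma_z$ would have period $h\leq\tau(z)$, and would
lie outside $M$ just before time $h$.

Up to an error flat at $X$, the submersion $\exp_x(hv)$ equals a map
$\psi(x)$ of $x$ alone, and $d\psi$ is invertible. The flow preserves
$\ip{v,dx}$. So $(d\psi^T)^{-1}$ preserves the length of covectors, to
infinite order at the covector dual to $X$. Since squared lengths are
quadratic forms, $\psi^*g-g$ is flat at $\pi(X)$. The same is then true of
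$\Scal\circ\psi-\Scal$, where $\Scal$ is the scalar curvature. With
$s_j=\D^j(\Scal\circ\pi)$, it follows in particular that
\begin{align}\label{scal}
  s_j(X)=s_j(X'),\qquad j=1,3,5,\dots,8n-1.
\end{align}

We show that for a generic metric these $4n$ equations have no solution with
$X\neq X'$. The function $s_j(x,v)$ is a homogeneous polynomial of degree $j$
in $v$, whose coefficients are rational in the $(j+2)$-jet of $g$ at $x$.
Replace $g$ near $x$ by $(1+f)g$, where $f$ is a homogeneous polynomial of
degree $j+2$ in normal coordinates. At $x$ this leaves $g$ and the $s_i$ with
$i<j$ unchanged, and adds $-(n-1)\,j!\,(\Delta f)(v)$ to $s_j$. The Euclidean
Laplacian $\Delta f$ can be any homogeneous polynomial of degree $j$. For odd
$j$ such polynomials separate distinct unit vectors.

The equations \eqref{scal} are therefore independent conditions on the jets
of $g$, whether or not the two base points coincide. Now eliminate the two
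directions. In coordinates, the jets, or pairs of jets at distinct points,
for which a solution exists form a semialgebraic set of codimension at least
$4n-2(n-1)>2n$. This set is a finite union of submanifolds. By the multijet
transversality theorem \cite[Ch.~II, \S4]{GoGu}, the jets and pairs of jets
of a residual set of metrics are transversal to any given countable family of
submanifolds. In these codimensions, transversal means disjoint.
\end{proof}

\begin{proof}[Proof of part {\rm(iii)}]
We use the Zoll metrics of revolution \cite[Ch.~4]{Be78}. Fix $0<r_0<\pi/2$
and a nonzero $f\in C_c^\infty((r_0,\pi-r_0))$ with $|f|<1$ and
$f(\pi-r)=-f(r)$. In polar coordinates $(r,\theta)\in[0,\pi]\times S^{n-1}$
on the sphere, let
$$g=(1+f(r))^2dr^2+\sin^2r\,d\theta^2,\qquad
  \tg=(1-f(r))^2dr^2+\sin^2r\,d\theta^2.$$
Take $M=\tM=\{r\geq r_0\}$. The antipodal map
$\iota(r,\theta)=(\pi-r,-\theta)$ is an isometry from $g$ to $\tg$ on the
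sphere. It preserves the band $W=\{r_0<r<\pi-r_0\}$, but it does not preserve
$M$.

A ray has Clairaut constant $m<\sin r_0$. It crosses $W$, passes through the
cap $\{r\geq\pi-r_0\}$, crosses $W$ again, and exits. For $g$, the time spent
and the angle swept in crossing $W$ are
$$\int_{r_0}^{\pi-r_0}\frac{(1+f)\sin r}{\sqrt{\sin^2r-m^2}}\,dr,\qquad
  \int_{r_0}^{\pi-r_0}\frac{(1+f)\,m}{\sin r\sqrt{\sin^2r-m^2}}\,dr.$$
Neither depends on $f$, which is odd about $\pi/2$. So in both polar caps the
complete geodesics $\gamma_z$ and $\tilde\gamma_z$ coincide, as parametrized
curves, with the round great circle that has the same initial data. It
follows that they have period $2\pi$, that $\tau=\tilde\tau<2\pi$, and that
$\beta=\tilde\beta$. Moreover,
$$\iota(\gamma_z(t))=\tilde\gamma_z(t+\pi),$$
because both sides are $\tg$-geodesics and they agree for small $t<0$.

Define a map $Y\to\tY$ to be $d\iota$ over $W$ and the identity over the cap
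$\{r\geq\pi-r_0\}$. By the above, it is a measure preserving bijection which
preserves both labels. Hence $F(Y)=\tF(\tY)$, and $F$ and $\tF$ push the
volumes forward to the same measure. Take $a=\ta=1$. For a small constant
$\eps>0$, put $k(x,v,-w)=\eps e^{t+t'}$ for $(x,v,w)\in Y$ and $k=\eps$
elsewhere, and define $\tk$ in the same way. These pairs are admissible and
$\kappa=\tilde\kappa=\eps$. Therefore $\alpha_0=\tilde\alpha_0$ and
$\alpha_1=\tilde\alpha_1$.

Finally, let $r(s)$ and $\tilde r(s)$ be the values of $r$ at distance $s$
from $\p M$ in the two metrics. An isometry would preserve the areas of the
level sets of this distance, and so give $\sin r(s)=\sin\tilde r(s)$. Both
functions increase from $r_0$, so they would agree until they reach $\pi/2$.
Then $1+f=1-f$ on $(r_0,\pi/2)$, which contradicts $f\not\equiv0$.
\end{proof}

\end{document}
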